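\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumplus}{\sideset{}{^+}\sum}
\renewcommand{\pmod}[1]{\,(\mathrm{mod}\,#1)}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\title{Simultaneous nonvanishing of six Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

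\begin{abstract}
We prove that for any six Dirichlet characters $\eta_1,\dots,\eta_6$, a positive proportion of the primitive characters $\chi$ of conductor at most $Q$ satisfy $L(1/2,\chi\eta_1)\cdots L(1/2,\chi\eta_6)\neq0$. The result is unconditional. Earlier positive proportion theorems, which concern a single modulus, reach three $L$-functions unconditionally and four under the Generalized Riemann Hypothesis. The proof has two parts. One is a twisted mixed sixth moment at the central point with a power saving, arranged so that all twenty main terms are diagonal. The other is a bound for the large values of a mollified $L$-function, which needs only the large sieve and replaces the conditional estimates for high mollified moments.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

A conjecture going back to Chowla \cite{Cho65} asserts that no Dirichlet $L$-function vanishes at $s=1/2$. Iwaniec and Sarnak \cite{IS99} proved nonvanishing for a proportion $1/3-\eps$ of the primitive characters to a large modulus. Khan, Mili\'cevi\'c and Ngo obtained $5/13-\eps$ for prime moduli \cite{KMN22}, and $1/3-\eps$ inside each Galois orbit modulo a high power of a fixed prime \cite{KMN16}.

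Chowla's conjecture implies that any characters $\eta_1,\dots,\eta_r$ have many common twists $\chi$ with
\[
L(\tfrac12,\chi\eta_1)\cdots L(\tfrac12,\chi\eta_r)\neq0 .
\]
This is the nonvanishing problem for Dirichlet twists of an $L$-function of degree $r$, and it becomes harder as $r$ grows. The pigeonhole principle would solve it only if the individual proportions exceeded $1-1/r$. For cuspidal $L$-functions, degree four was reached by Radziwi\l\l\ and Yang \cite{RY23}.

Michel and VanderKam \cite{MV02} obtained a positive proportion of simultaneous nonvanishing for three twists of a varying modular form. For Dirichlet $L$-functions, Zacharias \cite{Zac19} treated $r=3$ with $\chi$ running over the characters to a large prime modulus. Bui, Florea and Ngo \cite{BFN25} treated $r=2$ in Galois orbits modulo $p^k$, assuming the Generalized Riemann Hypothesis (GRH). Bui, Florea and Milinovich \cite{BFM26a} (see also \cite{BFM26b}) then treated $r=4$ modulo a prime $q$, again under GRH, for even $\eta_j$ with coprime squarefree conductors. Without GRH they found $q^{1/3-\eps}$ such characters.

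Higher moments become accessible if one also averages over the modulus. Huxley \cite{Hux70} bounded the sixth and eighth moments in this family. Conrey, Iwaniec and Soundararajan \cite{CIS12} evaluated the sixth moment with a short extra average along the critical line, and Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR24} removed that average. These asymptotic formulas involve neither distinct characters $\eta_j$ nor a mollifier. To our knowledge, for general characters and $r\geq5$ the literature does not provide even one common nonvanishing twist. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\eta_1,\dots,\eta_6$ be any Dirichlet characters. There is a constant $c>0$, depending on them, such that for all large $Q$ at least $cQ^2$ primitive characters $\chi$ of conductor at most $Q$ satisfy
\[
|L(\tfrac12,\chi\eta_j)|\geq c\,(\log Q)^{-1/2}\qquad\text{for all }1\leq j\leq6 .
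\]
In particular, the six central values are simultaneously nonzero for a positive proportion of all primitive characters.
\end{thm}

An auxiliary twist (see Section \ref{sec:final}) reduces the theorem to the following situation, which we assume until the end of Section \ref{sec:lb}:
\begin{equation}\label{eq:standing}
\eta_1,\dots,\eta_6\text{ are distinct primitive characters to the same modulus }D>1 .
\end{equation}
Fix a nonzero smooth function $W\geq0$ supported in $[1,2]$, and put
\[
\E[F]=\frac1Q\sum_{(q,D)=1}\frac{W(q/Q)}{q}\ \sumplus_{\chi\pmod q}F(\chi),\qquad \|F\|_r=\E[|F|^r]^{1/r},
\]
where the inner sum is over even primitive characters. Then $\E[1]\asymp1$. We write
\[
L_j=L(\tfrac12,\chi\eta_j),\qquad \Lambda=L_1L_2L_3\overline{L_4L_5L_6}.
\]
Fix a real smooth function $P$ supported in $(-1,1)$ with $P(0)=1$. For $\vartheta>0$ and $y=Q^\vartheta$, our mollifiers are
\[
\cM_j=\sum_{m\geq1}\frac{\mu(m)\chi\eta_j(m)}{\sqrt m}P\Big(\frac{\log m}{\log y}\Big).
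\]
Theorem \ref{thm:main} is deduced from the next two results.

\begin{thm}\label{thm:lb}
For every sufficiently small fixed $\vartheta>0$,
\[
\E\big[\Lambda\,\cM_1\cM_2\cM_3\overline{\cM_4\cM_5\cM_6}\big]=\E[1]+o(1).
\]
\end{thm}

To pass from such a formula to a positive proportion, one must show that it is not carried by a few large values. In \cite{BFN25,BFM26a} this is done with a higher mollified moment, bounded under GRH. For us the natural choice would be the mollified eighth moment, which lies just beyond the range of the large sieve. We prove the following substitute.

\begin{thm}\label{thm:ub}
There is a constant $C$, independent of $\vartheta$, with the following property. For every $0<\vartheta<1/100$ there is $K=K(\vartheta)$ such that for all large $Q$ and all $j$,
\[
\big\|\max(|L_j\cM_j|-K,0)\big\|_6\leq C\vartheta^{1/2}.
\]
\end{thm}

Theorem \ref{thm:lb} comes from a twisted moment. Let $\epsilon_j=\epsilon_j(\chi)$ be the root number of $L(s,\chi\eta_j)$. For a three-element set $I\subset\{1,\dots,6\}$, the product
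\[
\kappa_I(q)=\overline{\epsilon_4\epsilon_5\epsilon_6}\prod_{j\notin I}\epsilon_j
\]
depends only on $q$, and by \eqref{eq:root} below it is a unimodular constant times a character modulo $D$. For $\mathbf s=(s_1,\dots,s_6)$ let
\[
Z_I(\mathbf s;a,b;q)=\sum_{\substack{a\prod_{i\in I}n_i=b\prod_{j\notin I}n_j\\ (abn_1\cdots n_6,q)=1}}\ \prod_{i\in I}\frac{\eta_i(n_i)}{n_i^{1/2+s_i}}\prod_{j\notin I}\frac{\overline{\eta_j}(n_j)}{n_j^{1/2+s_j}} .
\]
This series continues analytically to $\mathbf s=\mathbf 0$ (Lemma \ref{lem:Z}).

\begin{thm}\label{thm:twisted}
There is an absolute constant $\delta_0>0$ such that, uniformly for positive integers $a,b\leq Q^{\delta_0}$ coprime to $D$,
\[
\E\big[\Lambda\,\chi(a)\overline\chi(b)\big]=\sum_{|I|=3}\E\big[\kappa_I(q)Z_I(\mathbf 0;a,b;q)\big]+O(Q^{-\delta_0}).
\]
\end{thm}

These are the twenty terms predicted by the recipe of \cite{CFKRS05}. We bound off-diagonal sums with the divisor switching of \cite{CIS11,CIS12} and, following \cite{CLMR24}, with Poisson summation and the Kuznetsov formula when the lengths are unbalanced. Our arrangement of the moment is different. We split each $L$-function separately and sort the six pieces by length. The functional equations then ensure that a variable on one side of the congruence and a variable on the other side never have a product much larger than $Q$. As a result no off-diagonal main term arises, and we need no information about multiplicative relations among the $\eta_j$.

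Applying Theorem \ref{thm:main} to the characters of an abelian field gives the following.

\begin{cor}
Let $F/\mathbb Q$ be an abelian extension of degree at most six. Then $L(1/2,\chi\circ N_{F/\mathbb Q})\neq0$ for a positive proportion of the primitive Dirichlet characters $\chi$.
\end{cor}

\begin{rem}
The average over $q$ is essential to our proof. Thus Theorem \ref{thm:main} does not contain the results of \cite{Zac19,BFN25,BFM26a}, which hold for one modulus and allow the $\eta_j$ to vary with it. The method does not reach seven $L$-functions, since we cannot estimate the unbalanced ranges of a mixed seventh moment.
\end{rem}

\section{Preliminaries}

\subsection{Notation}

We fix $\delta=10^{-3}$ and an absolute constant $\rho>0$ which is sufficiently small in terms of $\delta$. The letter $\eps$ denotes an arbitrarily small positive number and $A$ an arbitrarily large one, not always the same. Implied constants may depend on these, on $D$ and on fixed smooth functions. Constants in exponents of the form $O(\rho)$ are absolute. An asterisk restricts a sum to primitive characters, $\tau(\chi)$ is the Gauss sum, and $S(m,n;c)$ is the Kloosterman sum. For a sequence, $\|\cdot\|$ is its $\ell^2$ norm.

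Each of our estimates depends at most polynomially on finitely many derivatives of the smooth weights in it. We may therefore separate variables in such weights by Fourier or Mellin inversion at no cost.

\subsection{Character averages}

The large sieve \cite[Theorem 7.13]{IK04} gives
\begin{equation}\label{eq:LS}
\Big\|\sum_{n\leq N}c_n\chi(n)\Big\|_2^2\ll\Big(1+\frac N{Q^2}\Big)\sum_{n\leq N}|c_n|^2 .
\end{equation}
Its hybrid form \cite[Theorem 7.17]{IK04}, applied to the cube of an approximate functional equation, gives the standard bound
\begin{equation}\label{eq:sixth}
\sum_{f\leq F}\ \sumstar_{\psi\pmod f}\int_{-T}^T|L(\tfrac12+it,\psi)|^6\,dt\ll(FT)^\eps\big(F^2T+(FT)^{3/2}\big)\qquad(F,T\geq1).
\end{equation}
For $(mn,q)=1$ we have the orthogonality relation
\begin{equation}\label{eq:orth}
\sumplus_{\chi\pmod q}\chi(m)\overline\chi(n)=\frac12\sum_\pm\sum_{cd=q}\mu(d)\phi(c)\one_{m\equiv\pm n\pmod c}.
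\end{equation}

\begin{lem}\label{lem:gauss}
Let $\epsilon_\chi=\tau(\chi)/\sqrt q$. For $1\leq|k|\leq3$ and all $m,n$,
\[
\sumplus_{\chi\pmod q}\epsilon_\chi^k\,\chi(m)\overline\chi(n)\ll q^{1/2+\eps}.
\]
\end{lem}

\begin{proof}
By conjugation we may take $k>0$. Open the Gauss sums and apply \eqref{eq:orth}. For each factorization $q=cd$ we get a sum of $e((x_1+\dots+x_k)/q)$ over units $x_i$ modulo $q$ whose product is prescribed modulo $c$. If a prime $p$ divides $(c,d)$, the substitution $x_1\mapsto x_1+q/p$ shows that this sum vanishes. Otherwise it is $\mu(d)^k$ times a hyper-Kloosterman sum modulo $c$, which is $O(c^{(k-1)/2+\eps})$ by the bound of Deligne and Smith \cite{Smi79}.
\end{proof}

\begin{lem}\label{lem:Z}
The function $Z_I(\mathbf s;a,b;q)$ is holomorphic in the region $\Re s_j\geq-1/10$ $(1\leq j\leq6)$, and is $\ll(abq)^\eps(1+|\mathbf s|)^{O(1)}$ there.
\end{lem}

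\begin{proof}
The series has an Euler product. Divide it by $\prod_{i\in I,j\notin I}L(1+s_i+s_j,\eta_i\overline{\eta_j})$, which is entire by \eqref{eq:standing}. In the stated region the local factors of the quotient are $1+O(p^{-8/5})$ for $p\nmid abq$, and $O(1)$ for $p\mid abq$.
\end{proof}

\subsection{Approximate functional equations}

Let $\chi$ be even and primitive modulo $q$, with $(q,D)=1$, and let $\eta_j(-1)=(-1)^{\mathfrak a_j}$ with $\mathfrak a_j\in\{0,1\}$. Then
\begin{equation}\label{eq:fe}
L(\tfrac12+s,\chi\eta_j)=\epsilon_j\Big(\frac{qD}\pi\Big)^{-s}\gamma_j(s)L(\tfrac12-s,\overline{\chi\eta_j}),\qquad
\gamma_j(s)=\frac{\Gamma(\frac{1/2-s+\mathfrak a_j}2)}{\Gamma(\frac{1/2+s+\mathfrak a_j}2)},
\end{equation}
where, for a constant $\omega_j$ of modulus one,
\begin{equation}\label{eq:root}
\epsilon_j=\omega_j\,\eta_j(q)\chi(D)\epsilon_\chi .
\end{equation}
In particular $\overline{L_j}=\overline{\epsilon_j}L_j$, and so $\Lambda=\overline{\epsilon_4\epsilon_5\epsilon_6}\,L_1\cdots L_6$.

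By a \emph{block of length $N\geq1/2$ for $\eta_j$} we mean a sum
\[
B(\chi)=\sum_n\frac{\chi\eta_j(n)}{\sqrt n}f\Big(\frac nN,\frac qQ\Big),
\]
where $f$ is smooth, is supported in $[1,4]$ in the first variable, and has each of its derivatives bounded independently of $Q$ and $N$.

\begin{lem}\label{lem:dual}
A block $B$ of length $N\leq Q^2$ for $\eta_j$ can be written as
\[
B=\epsilon_j\sum_{N'}c_{N'}\overline{B_{N'}},\qquad c_{N'}\ll\min\Big\{\Big(\frac{NN'}Q\Big)^{1/3},\Big(\frac{NN'}Q\Big)^{-A}\Big\},
\]
where $N'\geq1/2$ runs over powers of two and $B_{N'}$ is a block of length $N'$ for $\eta_j$. Moreover $\|B\|_6\ll Q^\eps$. Keeping only the terms with $Q^{1-\rho}\leq NN'\leq Q^{1+\rho}$ introduces an error $O(Q^{-\rho/3+\eps})$ in the norm $\|\cdot\|_6$.
\end{lem}

\begin{proof}
Let $\widetilde f$ be the Mellin transform of $f$ in the first variable. Mellin inversion and \eqref{eq:fe} give
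\[
B=\epsilon_j\sum_n\frac{\overline{\chi\eta_j}(n)}{\sqrt n}f^*\Big(\frac{\pi nN}{qD}\Big),\qquad f^*(x)=\frac1{2\pi i}\int_{(-1)}\widetilde f(s)\gamma_j(s)x^s\,ds .
\]
The integrand is holomorphic for $\Re s<1/2$. Hence $f^*$ and its derivatives in $\log x$ and $q/Q$ are $O(\min(x^{1/3},x^{-A}))$, and a smooth dyadic partition gives the first claim. If $N\leq Q^{2/3}$, the norm bound is \eqref{eq:LS} applied to $B^3$. For larger $N$ it follows from the first claim, the terms with $N'>Q^{2/3}$ being estimated trivially. The last claim follows in the same way.
\end{proof}

Fix a real smooth function $V$ equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$, and put
\[
S_j=\sum_n\frac{\chi\eta_j(n)}{\sqrt n}V\Big(\frac n{Q^\delta}\Big).
\]

\begin{lem}\label{lem:afe}
We have $L_j=S_j+\epsilon_j\overline{S_j}+\epsilon_j\overline{G_j}+E_j$, where $\|E_j\|_6\ll Q^{-1/4}$ and $G_j$ is a sum of $O(\log Q)$ blocks for $\eta_j$ with lengths in $[Q^{\delta/2},Q^{1-\delta/2}]$.
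\end{lem}

\begin{proof}
Repeat the previous computation with $V$ in place of $f$. Now $\widetilde V$ has a simple pole of residue $1$ at $s=0$, so
\[
L_j=S_j+\epsilon_j\sum_n\frac{\overline{\chi\eta_j}(n)}{\sqrt n}V^*\Big(\frac{\pi nQ^\delta}{qD}\Big),\qquad V^*(x)=-\frac1{2\pi i}\int_{(-1)}\widetilde V(s)\gamma_j(s)x^s\,ds .
\]
Here $V^*(x)=1+O(x^{1/3})$ and $V^*(x)\ll x^{-A}$, with corresponding bounds for the derivatives. Subtract $\overline{S_j}$ from the sum and partition the remainder dyadically. The pieces of length less than $Q^{\delta/2}$ have weights $O(Q^{(2\delta-1)/3})$, and those of length greater than $Q^{1-\delta/2}$ are negligible.
\end{proof}

\subsection{Sums of Kloosterman sums}

We shall use Selberg's identity in the form \cite[Section 3]{Xi23}
\begin{equation}\label{eq:selberg}
\sum_{\substack{x_1,x_2\pmod c\\ x_1x_2\equiv t\pmod c}}e\Big(\frac{ux_1+vx_2}c\Big)=\sum_{h\mid(u,v,c)}h\,S\Big(\frac{uv}{h^2},t;\frac ch\Big),
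\end{equation}
valid for all integers $u,v,t$. The next lemma is a form of \cite[Theorem 9]{DI82} with a character in the modulus.

\begin{lem}\label{lem:kuz}
Let $\nu$ be a character modulo $D$, let $r,s\geq1$ be coprime with $D\mid r$, and put $R=rs$. Let $g$ be smooth and supported in $[1,2]$, and let $C,A_1,A_2\geq1/2$ satisfy $A_1A_2\ll C^2r$. For sequences $\alpha,\beta$ supported in $(A_1,2A_1]$ and $(A_2,2A_2]$,
\begin{multline*}
\sum_{\substack{s\mid c\\(c,r)=1}}\nu(c)g\Big(\frac cC\Big)\sum_{m,n}\alpha_m\beta_nS(m\overline r,\pm n;c)\\
\ll(CR)^\eps C\sqrt r\Big(1+\frac{A_1}R\Big)^{1/2}\Big(1+\frac{A_2}R\Big)^{1/2}\Big(1+\frac{C^2r}{(R+A_1)(R+A_2)}\Big)^{7/64}\|\alpha\|\,\|\beta\| .
\end{multline*}
\end{lem}

\begin{proof}
We use the results of \cite[Sections 4.1 and 4.2]{Dra17}, which extend those of \cite{DI82} to forms with nebentypus. Up to a unimodular factor depending only on $n$, the product $\nu(c)S(m\overline r,\pm n;c)$ is the Kloosterman sum of modulus $c\sqrt r$ for the cusps $\infty$ and $1/s$ of $\Gamma_0(R)$, with nebentypus $\overline\nu$. After separating variables, we apply the Kuznetsov formula with a test function supported at arguments of size $X=\sqrt{A_1A_2}/(C\sqrt r)\ll1$. This produces the factor $C\sqrt r$.

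In the normalization of the spectral large sieve, the Bessel transforms are $O(X^{-\eps}(1+|t|)^{-3})$ on the regular spectrum. At an exceptional parameter $t$ they are $O(X^{-2|t|-\eps})$, and $|t|\leq7/64$ by Kim and Sarnak \cite{Kim03}. Write $\alpha(f)$ for the sum of $\alpha_m$ against the normalized Fourier coefficients of $f$ at either cusp. The large sieve bounds the total of $|\alpha(f)|^2$ over the spectrum up to height $T\geq1$ by $O((T^2+A_1^{1+\eps}/R)\|\alpha\|^2)$. With Cauchy's inequality, this disposes of the regular spectrum.

For the exceptional spectrum we have, for $Y\geq1$,
\[
\sum_{f\text{ exceptional}}Y^{2|t_f|}|\alpha(f)|^2\ll A_1^\eps\big(1+\sqrt{A_1Y/R}\big)\big(1+\sqrt{A_1/R}\big)\|\alpha\|^2
\]
(see \cite[Theorem 5]{DI82} and \cite[Section 4.2]{Dra17}). Apply this to $\alpha$ and $\beta$ with $Y_i=1+R/A_i$. The factor left over is $(X^2Y_1Y_2)^{-|t_f|}$, and $(X^2Y_1Y_2)^{-1}=C^2r/((R+A_1)(R+A_2))$.
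\end{proof}

\section{Twisted moments}

\subsection{Reduction to products of blocks}

Most of this section is spent on the following estimate. Its hypotheses on the $\eta_j$ are just \eqref{eq:standing}, so it may be applied to them in any order.

\begin{prop}\label{prop:blocks}
Let $B_j$ be a block of length $N_j$ for $\eta_j$, where
\begin{equation}\label{eq:lengths}
N_iN_j\leq Q^{1+2\rho}\quad(i\leq3<j),\qquad\max_jN_j\geq Q^{\delta/3}.
\end{equation}
Let $\kappa$ be a character modulo $D$, and let $a,b\leq Q^\rho$ be coprime to $D$. Then
\[
\cT:=\E\big[\kappa(q)\chi(a)\overline\chi(b)B_1B_2B_3\overline{B_4B_5B_6}\big]\ll Q^{-\rho}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
We take $\delta_0=\rho/4$. Insert Lemma \ref{lem:afe} into $\Lambda=\overline{\epsilon_4\epsilon_5\epsilon_6}\,L_1\cdots L_6$ and expand. By H\"older's inequality and Lemma \ref{lem:dual}, the errors $E_j$ contribute $O(Q^{-1/4+\eps})$.

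Consider first a term in which the $j$th factor is $S_j$ for $j\in I$ and $\epsilon_j\overline{S_j}$ for $j\notin I$. It contains $\epsilon_\chi^{3-|I|}$, and otherwise involves only $\chi(m)\overline\chi(n)$ with $m,n\leq Q^{1/10}$. The sum of the absolute values of its coefficients is $O(Q^{3\delta})$. If $|I|\neq3$, its average is $O(Q^{-1/3})$ by Lemma \ref{lem:gauss}. If $|I|=3$, the part with $m\neq n$ satisfies the same bound, because only $c\leq2Q^{1/10}$ occur in \eqref{eq:orth}. The part with $m=n$ is the average of
\[
\frac{\kappa_I(q)}{(2\pi i)^6}\int_{(\eps)}\cdots\int_{(\eps)}Z_I(\mathbf s;a,b;q)\prod_{j=1}^6\widetilde V(s_j)Q^{\delta s_j}\,ds_j .
\]
Moving the contours in turn to $\Re s_j=-1/10$ gives $\kappa_I(q)Z_I(\mathbf 0;a,b;q)+O(Q^{-\delta/10+\eps})$.

Every other term contains some $G_j$. Splitting each $S_j$ into blocks, we are left with $O(Q^\eps)$ products in which the $j$th factor is $B$ or $\epsilon_j\overline B$, for a block $B$ of length $Q^x$, say. Put $u_j=x$ in the first case and $u_j=1-x$ in the second. Choose a three-element set $I$ such that $u_i\leq u_j$ whenever $i\in I$ and $j\notin I$.

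We now apply Lemma \ref{lem:dual} or its conjugate where necessary. For $i\in I$ we write the $i$th factor in terms of blocks of lengths between $Q^{u_i-\rho}$ and $Q^{u_i+\rho}$. For $j\notin I$ we write the $j$th factor in terms of $\epsilon_j$ times conjugates of blocks of lengths between $Q^{1-u_j-\rho}$ and $Q^{1-u_j+\rho}$. By H\"older's inequality the total error is $O(Q^{-\rho/3+\eps})$. The root numbers combine to $\kappa_I(q)$. After relabelling, the first condition in \eqref{eq:lengths} holds by the choice of $I$. The second holds because some $u_j$ lies in $[\delta/2,1-\delta/2]$. Proposition \ref{prop:blocks} completes the proof.
\end{proof}

\subsection{A mean value estimate}

We begin the proof of Proposition \ref{prop:blocks}. Put $M=N_1N_2N_3$ and $N=N_4N_5N_6$. By \eqref{eq:lengths} we have $MN\leq Q^{3+6\rho}$, and by conjugation we may assume $M\geq N$. Separating variables, we may also assume that the weights $f_j$ of the blocks do not depend on $q$, provided we allow $W$ to be any smooth function supported in $[1,2]$. Let
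\[
\alpha(m)=\sum_{m=an_1n_2n_3}\ \prod_{i\leq3}\frac{\eta_i(n_i)}{\sqrt{n_i}}f_i\Big(\frac{n_i}{N_i}\Big),\qquad
\beta(n)=\sum_{n=bn_4n_5n_6}\ \prod_{j\geq4}\frac{\eta_j(n_j)}{\sqrt{n_j}}f_j\Big(\frac{n_j}{N_j}\Big).
\]
These sequences are supported on integers coprime to $D$, of sizes $aM$ and $bN$ respectively, and $\|\alpha\|,\|\beta\|\ll Q^\eps$. By \eqref{eq:orth},
\begin{equation}\label{eq:T}
2Q\cT=\sum_\pm\sum_d\frac{\mu(d)}d\sum_c\kappa(cd)W\Big(\frac{cd}Q\Big)\frac{\phi(c)}c\sum_{\substack{m\equiv\pm n\pmod c\\(mn,cd)=1}}\alpha(m)\overline{\beta(n)} .
\end{equation}
For a character $\psi$, a real number $\tau$ and an integer $g\geq1$, put
\[
A(\psi,\tau;g)=\sum_m\alpha(gm)\psi(m)m^{-i\tau},\qquad B(\psi,\tau;g)=\sum_n\beta(gn)\psi(n)n^{-i\tau}.
\]
In these sums we allow each $n_j$ to be restricted to the integers coprime to a given number. All such numbers, as well as $g$ and the modulus of $\psi$, are at most $Q^{O(1)}$.

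\begin{lem}\label{lem:mean}
Uniformly in the coprimality restrictions,
\[
A(\psi,\tau;g)\ll Q^\eps(a/g)^{1/2}\cA(\psi,\tau),\qquad B(\psi,\tau;g)\ll Q^\eps(b/g)^{1/2}\cB(\psi,\tau),
\]
where $\cA$ and $\cB$ depend only on $\tau$ and on the primitive character inducing $\psi$. For $K,T\geq1$, real $u$ and any character $\nu$ modulo $D$,
\begin{multline}\label{eq:mean}
\sum_{k\leq K}\frac1{\phi(k)}\sum_{\psi\pmod k}\frac1T\int_{-T}^T\cA(\psi,\tau+u)\cB(\psi\nu,\tau)\,d\tau\\
\ll(KT)^\eps(1+|u|)^2\big(K+(KT)^{1/2}+Q^{1/2+\rho}T^{1/4}\big).
\end{multline}
Also, for $K\leq2Q$, and with restrictions that may vary with $k$,
\begin{equation}\label{eq:mean0}
\sum_{k\leq K}\frac1{\phi(k)}\sum_{\psi\pmod k}|A(\psi,0;g)B(\psi,0;g)|\ll\frac{Q^{\rho+\eps}}g\big(K+Q^{1/2+\rho}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $g'=g/(g,a)$. A triple with $g'\mid n_1n_2n_3$ can be written uniquely as $n_i=g_in_i'$, where $g_1g_2g_3=g'$ and $(n_1',g_2g_3)=(n_2',g_3)=1$. Hence $A(\psi,\tau;g)$ is a sum of $O(Q^\eps)$ products of three smooth character sums, with coefficients at most $(g')^{-1/2}$.

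Apply Mellin inversion to each character sum and move to the critical line. The missing Euler factors are $O(Q^\eps)$ there, so the integral is $O(Q^\eps\cL_i)$, where
\[
\cL_i=\int_\R\big|L\big(\tfrac12+i\tau+it,(\psi\eta_i)^*\big)\big|\frac{dt}{(1+|t|)^{10}}
\]
and $(\psi\eta_i)^*$ is the primitive character inducing $\psi\eta_i$. A pole is crossed only if $\psi$ is induced by $\overline{\eta_i}$. Since the $\eta_i$ are distinct, this happens for at most one $i$. The residue is then $O(N_i^{1/2}(1+|\tau|)^{-10})$, and the other two integrals are $O(Q^\eps(1+|\tau|))$. We may therefore take
\[
\cA=\cL_1\cL_2\cL_3+\one_{\operatorname{cond}\psi=D}\max_{i\leq3}N_i^{1/2},\qquad
\cB=\cL_4\cL_5\cL_6+\one_{\operatorname{cond}\psi=D}\max_{j\geq4}N_j^{1/2}.
\]

In \eqref{eq:mean}, a primitive character of conductor $f$ occurs with total weight $O(K^\eps/f)$. By H\"older's inequality and \eqref{eq:sixth}, the conductors $f\asymp F$ contribute $F+(FT)^{1/2}$ to the product of the six $\cL_j$, up to the factors in front of the bracket in \eqref{eq:mean}. Only $O(1)$ primitive characters contribute to the remaining terms. By \eqref{eq:lengths}, each polar term is $O(Q^{1/2+\rho})$, \emph{and so is the product of the two}. For each of these characters the mean of a product of three $\cL_j$ is $O((1+|u|)T^{1/4+\eps})$, by \eqref{eq:sixth} again. This proves \eqref{eq:mean}.

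Finally, $\cA(\psi,0)\ll\cA(\psi,\tau)$ for $|\tau|\leq1$, and likewise for $\cB$. Thus \eqref{eq:mean0} follows from the case $T=1$, $u=0$.
\end{proof}

Set $\Delta=Q^{3\rho}$. We call a part of \eqref{eq:T} \emph{acceptable} if it is $O(Q^{1-\rho})$. Detecting the congruence with characters modulo $c$ and using \eqref{eq:mean0}, we find that the terms with $d>\Delta$ contribute
\[
\ll Q^{\rho+\eps}\sum_{\Delta<d\leq2Q}\frac1d\Big(\frac Qd+Q^{1/2+\rho}\Big)\ll Q^{1-2\rho+\eps}.
\]
This is acceptable, and from now on $d\leq\Delta$ in \eqref{eq:T}.

\subsection{The range $M\leq Q^{2-\delta}$}

We first treat the diagonal terms, namely those with $m=n$ and the sign $+$. By Mellin inversion and Lemma \ref{lem:Z}, moving the contour of the longest block to real part $-1/10$ and the others to real part $0$, we have
\[
\sum_{(m,q)=1}\alpha(m)\overline{\beta(m)}\ll Q^{-\delta/30+\eps}
\]
for every $q\leq2Q$. So these terms are acceptable.

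In the other terms write $m=gm'$ and $n=gn'$ with $(m',n')=1$. We keep the condition $(mn,d)=1$ as a restriction on the $n_j$. The remaining conditions are $(c,g)=1$ and $c\mid m'\mp n'\neq0$. We use
\[
\one_{(c,g)=1}\frac{\phi(c)}c=\sum_{e\mid c}\frac{\mu(e)(e,g)}e,
\]
fix the sign $\sigma$ of $m'\mp n'$, and replace $c$ by its complementary divisor $\ell=|m'\mp n'|/c$. Up to a bounded factor independent of $m'$ and $n'$, the arithmetic weight becomes
\[
F(m',n')=\one_{e\ell\mid m'\mp n'}\ \kappa\Big(\frac{m'\mp n'}{e\ell}\Big).
\]
Put $k=e\ell D$. For our pairs $(m',n')$ this vanishes unless $(m'n',k)=1$. On units it is periodic modulo $k$ and satisfies $F(m',n')=\kappa(n')F(m'\overline{n'},1)$, and $F(\cdot,1)$ is supported on at most $D$ classes. Hence
\[
F(m',n')=\kappa(n')\sum_{\psi\pmod k}\widehat F(\psi)\psi(m')\overline\psi(n'),\qquad|\widehat F(\psi)|\leq D/\phi(k).
\]

Let $Y=\max(aM,bN)$ and $L=dY/Q$, so that $L\leq Q^{1-\delta+4\rho}$. Put $T=L/(g\ell)$. The smooth weight is $W(\sigma T(m\mp n)/Y)$, and it vanishes unless $T\gg1$. Multiply it by smooth cutoffs to $m\asymp aM$ and $n\asymp bN$ which equal $1$ on the supports of $\alpha$ and $\beta$, and call the result $w(m,n)$. Its derivatives along the dilations $(m,n)\mapsto(\lambda m,\lambda n)$ are bounded, and each application of $n\,\partial/\partial n$ costs $O(T)$. Its support has measure $O(1/T)$ with respect to $dm\,dn/(mn)$. Therefore
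\[
w(m,n)=\iint\widehat w(\tau,u)m^{-i(\tau+u)}n^{i\tau}\,d\tau\,du,\qquad\widehat w(\tau,u)\ll\frac1T\Big(1+\frac{|\tau|}T\Big)^{-A}(1+|u|)^{-A}.
\]

Lastly we remove the condition $(m',n')=1$ by M\"obius inversion, with a variable $h$. For fixed $d,g,h,e,\ell$ the sum is now
\[
\ll\frac{(e,g)}e\cdot\frac1{\phi(k)}\sum_{\psi\pmod k}\iint\big|\widehat w(\tau,u)A(\psi,\tau+u;gh)B(\psi\overline\kappa,\tau;gh)\big|\,d\tau\,du .
\]
Restrict $T$ to a dyadic range and $k$ to a dyadic range $k\asymp K$. Each $k$ arises from $O(Q^\eps)$ pairs $(e,\ell)$, and
\[
\frac{(e,g)}e\leq\min\Big(1,\frac ge\Big)\ll\min\Big(1,\frac L{KT}\Big).
\]
By Lemma \ref{lem:mean} and $T\leq L\leq Q$, these $e$ and $\ell$ contribute
\[
\ll\frac{Q^{\rho+\eps}}{gh}\min\Big(1,\frac L{KT}\Big)\big(K+(KT)^{1/2}+Q^{3/4+\rho}\big)\ll\frac{Q^{1-\delta+5\rho+\eps}}{gh}.
\]
The sums over $g$, $h$, $d$ and the dyadic ranges cost only powers of $\log Q$. The total is acceptable, and the proposition holds in this range.

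\subsection{The range $M/N\geq Q^{2+\delta}$}

Here we return to the definition of $\cT$ and apply Lemma \ref{lem:dual} to $B_1,B_2,B_3$. This introduces $\epsilon_\chi^3$. Up to a negligible error, the product of the six summation variables is now $O(Q^{3+3\rho}N/M)$. Lemma \ref{lem:gauss} gives
\[
\cT\ll Q^{-1/2+\eps}\big(Q^{3+3\rho}N/M\big)^{1/2}\ll Q^{-\delta/2+2\rho}\ll Q^{-\rho}.
\]

\subsection{The remaining range}

We may now assume that
\begin{equation}\label{eq:range3}
Q^{2-\delta}<M<Q^{5/2+\delta},\qquad N\leq Q^{3+6\rho}/M,\qquad N_3\leq M^{1/3},
\end{equation}
the last inequality after reordering $N_1,N_2,N_3$.

We first simplify the arithmetic conditions in \eqref{eq:T}. Write $\phi(c)/c=\sum_{e\mid c}\mu(e)/e$. By \eqref{eq:mean0} the terms with $e>\Delta$ contribute $O(Q^{1+\rho+\eps}/\Delta)$, which is acceptable.

In view of the congruence, the condition $(mn,c)=1$ is equivalent to the two conditions $(an_3,c)=1$ and $(n,c)=1$. We keep the first and detect the second by $\sum_{f\mid(n,c)}\mu(f)$. To bound the terms with $f>\Delta$, group them according to $g=(n,c)=(m,c)>\Delta$. Then $m/g$ and $n/g$ are units modulo $c/g$, and we detect the congruence between them with characters modulo $c/g$. By \eqref{eq:mean0} these terms contribute
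\[
\ll Q^{\rho+\eps}\sum_{\Delta<g\leq2Q}\frac1g\Big(\frac Qg+Q^{1/2+\rho}\Big),
\]
which is acceptable.

Next we remove the condition $(n_1n_2,d)=1$ by M\"obius inversion, writing $n_i=d_im_i$ with $d_i\mid d$. We keep $(n,d)=1$, so the congruence forces $(d_1d_2,c)=1$. Put
\[
r=ad_1d_2n_3,\qquad s=[e,f],\qquad N_i'=N_i/d_i .
\]
Then $N_3\leq r\ll Q^{7\rho}N_3$. Summing trivially over $d,e,f,d_1,d_2$ and $n_3$, we obtain
\begin{equation}\label{eq:TU}
\cT\ll Q^{-\rho}+Q^{-1+O(\rho)}N_3^{1/2}\max|U|,
\end{equation}
where
\[
U=\sum_{\substack{s\mid c\\(c,rD)=1}}\kappa(c)W\Big(\frac{cd}Q\Big)\sum_n\beta'(n)\sum_{rm_1m_2\equiv\pm n\pmod c}\ \prod_{i=1}^2\frac{\eta_i(m_i)}{\sqrt{m_i}}f_i\Big(\frac{m_i}{N_i'}\Big).
\]
Here $\beta'$ does not depend on $c$, and $|\beta'|\leq|\beta|$.

Apply Poisson summation modulo $cD$ to $m_1$ and $m_2$. By the Chinese remainder theorem and \eqref{eq:selberg}, the innermost sum equals
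\begin{multline*}
\tau(\eta_1)\tau(\eta_2)\,\eta_1\eta_2(c)\frac{\sqrt{N_1'N_2'}}{(cD)^2}\sum_{u,v\in\mathbb Z}\overline{\eta_1}(u)\overline{\eta_2}(v)\,\Phi_1\Big(\frac{uN_1'}{cD}\Big)\Phi_2\Big(\frac{vN_2'}{cD}\Big)\\
\times\sum_{h\mid(u,v,c)}h\,S\Big(\frac{uv}{h^2}\,\overline{rD^2},\pm n;\frac ch\Big),
\end{multline*}
where $\Phi_i$ is the Fourier transform of $x^{-1/2}f_i(x)$. Since $D>1$, the terms with $uv=0$ vanish.

Fix $h$ and write $u=hu'$, $v=hv'$, $c=hc'$. Then $c'\asymp C:=Q/(dh)$, and $c'$ runs over the multiples of $s/(s,h)$ coprime to $rD$. By the decay of the $\Phi_i$ we may assume $|u'|\leq Q^\eps C/N_1'$ and $|v'|\leq Q^\eps C/N_2'$. Since $d_1d_2\leq d^2$, this gives
\[
|u'v'|\leq A_0:=\frac{Q^{2\eps}C^2}{N_1'N_2'}\leq\frac{Q^{2+2\eps}N_3}M\leq Q^{\delta+2\eps}N_3 .
\]
Split $u',v',n$ dyadically and by sign, and separate the variables in $\Phi_1$ and $\Phi_2$. We treat $|u'v'|$ as one variable, whose coefficients have norm $O(Q^\eps A_0^{1/2})$.

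We apply Lemma \ref{lem:kuz} with $\nu=\kappa\eta_1\eta_2$, and with $rD^2$ and $s/(s,h)$ in place of $r$ and $s$; if these two are not coprime, the sum is empty. We have $A_1\leq A_0$ and $A_2\asymp bN$. The hypothesis of the lemma holds because $A_0bN/(C^2r)\ll Q^{\rho+2\eps}N/M\ll1$ by \eqref{eq:range3}.

Put $H=N_3+N$. The level $R$ is at least $rD^2$, and so
\[
1+\frac{A_1}R\ll Q^{\delta+2\eps},\qquad r\Big(1+\frac{A_2}R\Big)\ll Q^{7\rho}H,\qquad\frac{C^2rD^2}{(R+A_1)(R+A_2)}\ll\frac{Q^2}H .
\]
The other factors multiply to
\[
\frac{\sqrt{N_1'N_2'}}{hC^2}\cdot C\cdot A_0^{1/2}=\frac{Q^\eps}h .
\]
Summing over $h\leq2Q$, we conclude that $U\ll Q^{\delta/2+O(\rho)}H^{1/2}(Q^2/H)^{7/64}$.

Write $M=Q^x$. By \eqref{eq:range3} and \eqref{eq:TU},
\[
\cT\ll Q^{-\rho}+Q^{E(x)+\delta/2+O(\rho)},\qquad E(x)=-1+\frac x6+\frac7{32}+\frac{25}{64}\max\Big(\frac x3,3-x\Big).
\]
The function $E$ is convex and its slopes are less than $1$ in absolute value. Moreover $E(2)=-11/192$ and $E(5/2)=-5/128$. Thus $E(x)\leq-5/128+\delta$ in the range \eqref{eq:range3}, and Proposition \ref{prop:blocks} is proved. \qed

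\section{Proof of Theorem \ref{thm:ub}}

We fix $j$ and write $\psi=\chi\eta_j$, $L=L_j$, $\cM=\cM_j$ and $x_n=\log n/\log Q$. In this section implied constants are independent of $\vartheta$ unless we indicate otherwise. For a sequence $c$ put
\[
[c]=\sum_n\frac{c(n)\psi(n)}{\sqrt n},\qquad\tn c^6=\sum_n\frac{(|c|*|c|*|c|)(n)^2}n .
\]
The quantity $\tn c$ is the $L^6$ norm of $\sum_n|c(n)|X(n)/\sqrt n$, where $X$ is a Steinhaus random multiplicative function. It is therefore subadditive, as well as monotone in $|c|$. By \eqref{eq:LS},
\begin{equation}\label{eq:transfer}
\|[c]\|_6\ll\tn c\qquad\text{if $c$ is supported on $x_n\leq2/3$.}
\end{equation}

\subsection{A majorant for the coefficients}

We use the Fourier representation of smooth sieve weights, as in \cite[Appendix D]{GT10}. For smooth compactly supported $U$ we have
\begin{equation}\label{eq:fourier}
U(t)=\int_\R\check U(\xi)e^{-(1+i\xi)t}\,d\xi,\qquad\check U(\xi)\ll_k\frac{\mathcal S_k(U)}{(1+|\xi|)^k},\qquad\mathcal S_k(U)=\sum_{l\leq k}\int_\R e^t|U^{(l)}(t)|\,dt .
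\end{equation}
Let
\[
c_U(n)=\sum_{d\mid n}\mu(d)P\Big(\frac{\log d}{\log y}\Big)U\Big(\frac{\log(n/d)}{\log y}\Big).
\]
Only the values of $U$ on $[0,\infty)$ matter here, and we cut $U$ off smoothly on $[-1,0]$ without further mention.

\begin{lem}\label{lem:majorant}
There are an absolute constant $k$ and a sequence $h\geq0$, depending only on $y$, such that $|c_U(n)|\ll\mathcal S_k(U)h(n)$ for every $U$, and $\tn h\ll1$. If $0<\lambda<1$ and $h^{(\lambda)}$ is the restriction of $h$ to the integers having a prime factor $p\leq y^\lambda$, then $\tn{h^{(\lambda)}}\ll\lambda^{1/3}$.
\end{lem}

\begin{proof}
For $T\geq2$ let $t_p=\min(2,T\log p/\log y)$ and $h_T(n)=n^{-1/\log y}\prod_{p\mid n}t_p$. If $s=(1+i\xi)/\log y$ and $w=(1+i\xi')/\log y$ with $|\xi-\xi'|\leq T$, then
\[
\Big|\sum_{d\mid n}\mu(d)d^{-w}(n/d)^{-s}\Big|=|n^{-s}|\prod_{p\mid n}|1-p^{s-w}|\leq h_T(n).
\]
The series for $\tn{h_T}^6$ is an Euler product with factors $1+O(t_p^2p^{-1-2/\log y})$. Splitting the primes at $y^{1/T}$ and $y$ gives $\sum_pt_p^2p^{-1-2/\log y}\ll\log T$, so the product is $T^{O(1)}$. Restricting the series to the integers with a prime factor $p\leq y^\lambda$ multiplies this bound by $O(\sum_{p\leq y^\lambda}t_p^2/p)=O(T^2\lambda^2)$. Hence $\tn{h_T}\ll T^B$ and $\tn{h_T^{(\lambda)}}\ll\lambda^{1/3}T^B$ for an absolute constant $B$. By \eqref{eq:fourier} we may take $h=\sum_TT^{-B-1}h_T$, with $T=2,4,8,\dots$.
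\end{proof}

\subsection{Passing to a Dirichlet polynomial}

Fix a real smooth function $v_0$ which equals $1$ on $(-\infty,-1]$ and satisfies $v_0(t)+v_0(-t)=1$. Put
\[
v(x)=v_0\Big(\frac{x-1/2}\vartheta\Big),\qquad A=\sum_n\frac{\psi(n)}{\sqrt n}v(x_n).
\]

\begin{lem}\label{lem:poly}
We have $\|(L-A-\epsilon_j\overline A)\cM\|_6\ll_\vartheta1/\log Q$.
\end{lem}

\begin{proof}
The function $\widetilde v(z)=-z^{-1}\int v'(x)e^{zx}dx$ has residue $1$ at $z=0$ and decays rapidly on vertical lines. Since $v'(x)=v'(1-x)$, it satisfies $\widetilde v(-z)=-e^{-z}\widetilde v(z)$. Write $A$ as the integral of $\widetilde v(z)L(\frac12+z/\log Q,\psi)$, move the contour to the left and use \eqref{eq:fe}. This gives
\[
L=A+\epsilon_j\sum_n\frac{\overline\psi(n)}{\sqrt n}v_q(n),\qquad v_q(n)=\frac1{2\pi i}\int_{(1)}\widetilde v(z)G_q\Big(\frac z{\log Q}\Big)e^{-zx_n}\,dz,
\]
where $G_q(s)=(qD/(\pi Q))^s\gamma_j(-s)$. Moving the contour far to the right shows that $v_q(n)$ decays faster than any power of $n/Q^{1/2+\vartheta}$. We may therefore insert the factor $v(x_n-3\vartheta)$, which is $1$ for $x_n\leq1/2+2\vartheta$, with a negligible error.

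On the line $\Re z=1$ we have $G_q(z/\log Q)=1+O(|z|/\log Q)$, and the term $1$ gives $\epsilon_j\overline A$. Up to a negligible error it follows that
\[
|(L-A-\epsilon_j\overline A)\cM|\ll\frac1{\log Q}\int_{(1)}|z\widetilde v(z)|\,\big|[c_{U_z}]\big|\,|dz|,\qquad U_z(t)=e^{-\overline z\vartheta t}v(\vartheta t-3\vartheta).
\]
The sequence $c_{U_z}$ is supported on $x_n\leq1/2+5\vartheta$. By \eqref{eq:transfer} and Lemma \ref{lem:majorant} we have $\|[c_{U_z}]\|_6\ll_\vartheta|z|^k$, and the lemma follows.
\end{proof}

\subsection{Splitting according to prime factors}

Since $|(A+\epsilon_j\overline A)\cM|\leq2|A\cM|$, it is enough to prove Theorem \ref{thm:ub} with $A\cM$ in place of $L\cM$. We have $A\cM=[c]$, where
\[
c(n)=\sum_{d\mid n}\mu(d)P(x_d/\vartheta)v(x_{n/d})
\]
is supported on $x_n\leq1/2+2\vartheta$. Let $0<\lambda<1$ be a parameter. Write $c=c_1+c_2+c_3$, where $c_1$ is the restriction of $c$ to the integers having a prime factor with $x_p>1/2-7\vartheta$, and $c_2$ is its restriction to those of the remaining integers which have a prime factor with $x_p\leq\lambda\vartheta$.

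\smallskip
\emph{A large prime factor.} Let $\mathcal P$ be the set of primes with $1/2-7\vartheta<x_p\leq1/2+2\vartheta$. If $c_1(n)\neq0$, then $n=pm$ with $p\in\mathcal P$ and $x_m<9\vartheta$. Since $p>y$,
\[
c(pm)=c_{U_p}(m),\qquad U_p(t)=v_0\Big(t+\frac{x_p-1/2}\vartheta\Big).
\]
The function $U_p$ vanishes for $t\geq8$. Hence $\mathcal S_k(U_p)\ll1$, uniformly in $p$ \emph{and in $\vartheta$}. By Lemma \ref{lem:majorant} we have $|c_1(pm)|\ll h(m)$. No prime of $\mathcal P$ divides any of these $m$, so
\[
\tn{c_1}\ll\tn{\one_{\mathcal P}}\cdot\tn h\ll\Big(\sum_{p\in\mathcal P}\frac1p\Big)^{1/2}\ll\vartheta^{1/2}.
\]

\smallskip
\emph{A small prime factor.} Lemma \ref{lem:majorant}, with $U(t)=v(\vartheta t)$, gives $\tn{c_2}\ll_\vartheta\lambda^{1/3}$. We fix $\lambda=\lambda(\vartheta)$ so that $\tn{c_2}\leq\vartheta$.

\smallskip
\emph{The remaining integers.} Let $\mathcal R$ be the set of $n$ with $x_n\leq1/2+2\vartheta$ all of whose prime factors have $x_p\in(\lambda\vartheta,1/2-7\vartheta]$. Such an integer has at most $l_0=1/(\lambda\vartheta)$ prime factors, counted with multiplicity. It follows that $\tn{\one_{\mathcal R}}\ll_\vartheta1$, and that the indicator function of the non-squarefree elements of $\mathcal R$ has norm $o(1)$.

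For squarefree $n=p_1\cdots p_l$ we have $c(n)=\Psi_l(x_{p_1},\dots,x_{p_l})$, where
\[
\Psi_l(t_1,\dots,t_l)=\sum_{S\subset\{1,\dots,l\}}(-1)^{|S|}P\Big(\frac1\vartheta\sum_{i\in S}t_i\Big)v\Big(\sum_{i\notin S}t_i\Big).
\]
This function is symmetric, Lipschitz and independent of $Q$, and it vanishes when $\sum t_i\geq1/2+2\vartheta$. Divide $(\lambda\vartheta,1/2-7\vartheta]$ into $J$ equal intervals $I_1,\dots,I_J$, with right endpoints $b_1,\dots,b_J$. Put
\[
\Pi_i=\sum_{x_p\in I_i}\frac{\psi(p)}{\sqrt p},\qquad R=\sum_{0\leq l\leq l_0}\frac1{l!}\sum_{i_1,\dots,i_l}\Psi_l(b_{i_1},\dots,b_{i_l})\Pi_{i_1}\cdots\Pi_{i_l}.
\]
Then $R=[r]$ for a sequence $r$ supported on $\mathcal R$. Both $r$ and $c_3$ are $O_\vartheta(1)$, and they differ by $O_\vartheta(1/J)$ at squarefree integers. We fix $J=J(\vartheta)$ so that $\tn{c_3-r}\leq\vartheta$ for large $Q$. By \eqref{eq:transfer} we have shown that
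\begin{equation}\label{eq:AMR}
\|A\cM-R\|_6\ll\vartheta^{1/2}.
\end{equation}

The purpose of removing the large primes is that $R^3\Pi_i$ has length at most
\[
Q^{3(1/2+2\vartheta)+1/2-7\vartheta}\leq Q^2 .
\]
Its coefficients are $O_\vartheta(n^{-1/2})$ and are supported on integers with no prime factor below $Q^{\lambda\vartheta}$. So \eqref{eq:LS} gives $\E[|R|^6|\Pi_i|^2]\ll_\vartheta1$. Let $\mathcal G$ be the set of characters with $\max_i|\Pi_i|\leq K_0$. Then
\[
\E\big[|R|^6(1-\one_{\mathcal G})\big]\leq K_0^{-2}\sum_{i\leq J}\E\big[|R|^6|\Pi_i|^2\big]\leq\vartheta^6
\]
if $K_0=K_0(\vartheta)$ is large enough. On $\mathcal G$, the function $R$ is bounded in terms of $\vartheta$, because it is a fixed polynomial in $\Pi_1,\dots,\Pi_J$. Together with \eqref{eq:AMR} and Lemma \ref{lem:poly}, this proves Theorem \ref{thm:ub}. \qed

\section{Proof of Theorem \ref{thm:lb}}\label{sec:lb}

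Let $\vartheta<\delta_0/4$. Expand the mollifiers and apply Theorem \ref{thm:twisted} with $a=m_1m_2m_3$ and $b=m_4m_5m_6$. The errors total $O(y^3Q^{-\delta_0})=o(1)$. The main term is $\sum_{|I|=3}\E[\kappa_I(q)J_I(q)]$, where
\[
J_I(q)=\sum_{m_1,\dots,m_6}\ \prod_{i\leq3}\eta_i(m_i)\prod_{j\geq4}\overline{\eta_j}(m_j)\prod_{l=1}^6\frac{\mu(m_l)}{\sqrt{m_l}}P\Big(\frac{\log m_l}{\log y}\Big)\cdot Z_I(\mathbf 0;a,b;q).
\]
Put $I_0=\{1,2,3\}$. Since $\kappa_{I_0}=1$, it suffices to show that $J_I(q)=\one_{I=I_0}+o(1)$ uniformly in $q\leq2Q$.

Replace $\mathbf 0$ by $(s,\dots,s)$ with $s>0$, and insert \eqref{eq:fourier} for $P$. Writing $w_l=(1+i\xi_l)/\log y$, we obtain the absolutely convergent expression
\[
\int_{\R^6}\prod_{p\nmid q}E_p(s,\mathbf w)\prod_{l=1}^6\check P(\xi_l)\,d\xi_l .
\]
Here $E_p(s,\mathbf w)$ is the mean over the circle $|z|=1$ of
\[
\frac{\prod_{i\leq3}(1-\eta_i(p)zp^{-1/2-w_i})\prod_{j\geq4}(1-\overline{\eta_j}(p)\overline zp^{-1/2-w_j})}{\prod_{i\in I}(1-\eta_i(p)zp^{-1/2-s})\prod_{j\notin I}(1-\overline{\eta_j}(p)\overline zp^{-1/2-s})}.
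\]
Thus, for $s\geq0$ and $\Re w_l\geq0$,
\[
E_p=1+\frac1p\Big(\sum_{i\in I}\frac{\eta_i(p)}{p^s}-\sum_{i\leq3}\frac{\eta_i(p)}{p^{w_i}}\Big)\Big(\sum_{j\notin I}\frac{\overline{\eta_j}(p)}{p^s}-\sum_{j\geq4}\frac{\overline{\eta_j}(p)}{p^{w_j}}\Big)+O(p^{-2}).
\]
Accordingly $\prod_{p\nmid q}E_p=R_I(s,\mathbf w)H_I(s,\mathbf w)$, where
\[
R_I=\frac{\prod_{i\in I,\,j\notin I}L(1+2s,\eta_i\overline{\eta_j})\prod_{i\leq3,\,j\geq4}L(1+w_i+w_j,\eta_i\overline{\eta_j})}{\prod_{i\in I,\,j\geq4}L(1+s+w_j,\eta_i\overline{\eta_j})\prod_{i\leq3,\,j\notin I}L(1+s+w_i,\eta_i\overline{\eta_j})}.
\]
The local factors of $H_I$ are $1+O(p^{-2})$ for $p\nmid q$ and $1+O(p^{-1})$ for $p\mid q$, and differentiating them in $\mathbf w$ costs a factor $\log p$. Hence $H_I$ and its gradient are $O((\log\log Q)^{O(1)})$.

For a nonprincipal character $\eta$ modulo $D$, the functions $L(1+w,\eta)^{\pm1}$ and their derivatives are $O(1+|w|)$ in $\Re w\geq0$, by the classical zero-free region. For the principal character, $L(1+w,\eta)^{-1}\ll|w|$ there. We may therefore let $s\to0$ under the integral.

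If $I\neq I_0$, then $I$ contains some $j\geq4$. The denominator of $R_I$ then contains the $L$-function of the principal character at $1+w_j$, while no principal character occurs in the numerator. If $I=I_0$, no principal character occurs at all, and $R_I$, $H_I$ and every $E_p$ equal $1$ at $s=0$, $\mathbf w=\mathbf 0$. In both cases
\[
R_I(0,\mathbf w)H_I(0,\mathbf w)=\one_{I=I_0}+O\Big(|\mathbf w|\big((1+|\mathbf w|)\log\log Q\big)^{O(1)}\Big).
\]
Since $\int\check P=P(0)=1$, we conclude that $J_I(q)=\one_{I=I_0}+O((\log\log Q)^{O(1)}/\log y)$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:final}

We first reduce to \eqref{eq:standing}. Replacing $\eta_j$ by the primitive character that induces it changes $L(1/2,\chi\eta_j)$ by a factor bounded above and below. After deleting repetitions and adding new characters, we may therefore assume that the $\eta_j$ are primitive and distinct, with conductors $D_j$.

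Let $D=(2D_1\cdots D_6)^2$, and choose a primitive character $\eta_0$ modulo $D$. Each prime divisor of $D$ divides $D$ to a higher power than it divides any $D_j$. So the $\eta_0\eta_j$ are distinct primitive characters modulo $D$. If $\chi$ is primitive modulo $q$ and $(q,D)=1$, then $\chi\eta_0$ is primitive modulo $qD$, and the map $\chi\mapsto\chi\eta_0$ is injective. After replacing $\eta_j$ by $\eta_0\eta_j$ and $Q$ by $Q/(2D)$, it remains to work under \eqref{eq:standing}, and to find a set $\mathcal N'$ with $\E[\one_{\mathcal N'}]\gg1$ on which all $|L_j|\gg(\log Q)^{-1/2}$.

Let $C$ be the constant of Theorem \ref{thm:ub}. Fix $\vartheta<1/100$ so small that Theorem \ref{thm:lb} applies and that $2C\vartheta^{1/2}\leq(\E[1]/3)^{1/6}$ for large $Q$. Put $F_j=L_j\cM_j$, and let $\mathcal N$ be the set of characters with $|F_1\cdots F_6|\geq1/2$. By Theorem \ref{thm:lb}, H\"older's inequality and Theorem \ref{thm:ub},
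\[
\frac{\E[1]}3\leq\E\big[\one_{\mathcal N}|F_1\cdots F_6|\big]\leq\prod_{j=1}^6\|\one_{\mathcal N}F_j\|_6\leq\Big(K\,\E[\one_{\mathcal N}]^{1/6}+C\vartheta^{1/2}\Big)^6 .
\]
Hence $\E[\one_{\mathcal N}]\geq\E[1]/(3(2K)^6)\gg1$.

Finally, $\|F_j\|_6\ll1$ by Theorem \ref{thm:ub}, and $\|\cM_j\|_2^2\ll\log Q$ by \eqref{eq:LS}. For a large constant $K'$, Chebyshev's inequality gives a subset $\mathcal N'\subset\mathcal N$ with $\E[\one_{\mathcal N'}]\gg1$ on which $|F_j|\leq K'$ and $|\cM_j|\leq K'(\log Q)^{1/2}$ for all $j$. On this set $|F_j|\geq1/(2K'^5)$, and therefore
\[
|L_j|\geq\frac1{2K'^6(\log Q)^{1/2}}\qquad(1\leq j\leq6).
\]
This completes the proof. \qed

\end{document}
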